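# Metastable energy strata in the Fermi–Pasta–Ulam experiment beyond all polynomial times

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Fermi–Pasta–Ulam chain of $N$ particles with fixed ends is considered, with its original initial value: only the first Fourier mode is excited, with energy of order $N^{-3}$. Exponentially decaying energy strata have been known to persist for times of order $N^4$ if the amplitude is small. It is shown here that, for almost every amplitude, large or small, the strata and the recurrence to the first mode persist for times $N^r$, for every $r$. The same holds for the Störmer–Verlet discretization with any fixed step-size below the linear stability limit. The required non-resonance condition concerns the infinitely many Korteweg–de Vries frequencies of a cosine. It is proved with the amplitude as the only parameter.

**Mathematics Subject Classification (2020):** 37K60, 37K55, 65P10, 11J83.

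**Keywords:** Fermi–Pasta–Ulam problem, metastability, modulated Fourier expansion, Störmer–Verlet method, small divisors.

## 1 Introduction

We consider the finite difference discretization of a weakly nonlinear string,
$$\ddot q_n=F(q_{n+1}-q_n)-F(q_n-q_{n-1}),\qquad 0<n<N,\qquad q_0=q_N=0,\tag{1}$$
where $F(\rho)=\rho+\alpha\rho^2+O(\rho^3)$ is smooth and $\alpha\neq0$. The initial value is
$$q_n(0)=\frac AN\sin\frac{\pi n}{N},\qquad \dot q_n(0)=0.\tag{2}$$
This is the experiment of Fermi, Pasta, Ulam and Tsingou [9], scaled so that dispersion and nonlinearity balance as $N\to\infty$ with $A$ fixed. They observed that the energy stays in a few low modes and returns almost completely to the first one. How long this lasts is the metastability question of the FPU problem; see the survey [2].

Energy strata arising from a single mode were studied for the nonlinear Klein–Gordon equation by Gauckler, Hairer, Lubich and Weiss [11], and for its discretizations by Gauckler and Weiss [12]. There the solution is close to a linear one, and a mass parameter removes resonances. This gives arbitrary polynomial time scales. Problem (1)–(2) has neither feature. Its limit is a fully nonlinear solution of the Korteweg–de Vries (KdV) equation [22] with infinitely many frequencies, and the amplitude is the only parameter of that solution.

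In the present paper we show that the strata of (1)–(2) nevertheless survive every power of $N$, for almost every $A$. The result covers both the exact solution and the numerical one, without a numerical non-resonance condition. It is stated in Section 2 and proved in Sections 3–6.

Related results of a different kind include KAM theory at fixed $N$ [14, 21], bounds for packets of modes at finite total energy [5], and stability of KdV actions near finite-gap tori [15]. Tori of full dimension are usually constructed with infinitely many parameters, as in [6]. For a prescribed initial value these are not available, and Section 6 replaces them by an arithmetic argument.

## 2 Statement of the main result

### 2.1 Metastable energy strata revisited

The mode energies are
$$E_m=\tfrac12\dot Q_m^2+2\sin^2\!\Big(\frac{\pi m}{2N}\Big)Q_m^2,\qquad Q_m=\sqrt{\frac2N}\sum_n q_n\sin\frac{\pi mn}N,\qquad 0<m<N.$$
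For (2), $E_1(0)$ is of order $N^{-3}$. Bambusi and Ponno [4] proved exponential decay of $E_m$ in $m$, up to a small remainder, on the time scale $N^3$ on which the strata form. Bambusi and Maspero [3] reached times of order $N^4$ for small amplitudes. (Both treat periodic chains, of which (1) is an invariant subsystem.) Hairer and Lubich [13] covered longer times at much smaller energies. Gallone, Ponno and Rink [10] found that asymptotic integrability generally ends at third order, and conjectured that thermalization takes at least a time $N^7$.

### 2.2 The Störmer–Verlet method

For a step-size $0<\tau<1$ we replace $\ddot q(t)$ and $\dot q(t)$ in (1), (2) and $E_m$ by
$$\frac{q(t+\tau)-2q(t)+q(t-\tau)}{\tau^2}\qquad\text{and}\qquad\frac{q(t+\tau)-q(t-\tau)}{2\tau},\qquad t\in\tau\mathbb Z.$$
The restriction $\tau<1$ is the usual CFL condition. The value $\tau=0$ will stand for the differential equation. Throughout, $\tau\in[0,1)$ is fixed, and
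$$a=-\frac{\alpha A}{\pi(1-\tau^2)},\qquad u^a(x)=2a\cos x.$$

### 2.3 Energy strata beyond all polynomial times

We recall the Birkhoff coordinates of $u_t=-u_{xxx}+6uu_x$ on $\mathbb R/2\pi\mathbb Z$, from [18, Theorem 1.1] in the complex form of [17, Section 1]. There is a real-analytic diffeomorphism $\Phi:u\mapsto z=(z_j)_{j\ne0}$, with inverse $\Psi$, from the real $H^1$ functions of mean zero onto the sequences with $z_{-j}=\bar z_j$ and $\sum j^2|z_j|^2<\infty$. Its differential at $0$ is the Fourier transform. Put $(R_\theta z)_{\pm j}=e^{\pm i\theta_j}z_{\pm j}$, $(Jz)_j=z_{-j}$ and $\mathbf j=(1,2,3,\dots)$. We use the following facts.

* **(K1)** The flow is $z\mapsto R_{t\omega(z)}z$. The frequencies $\omega_j$ are invariant under $R_\theta$. They are holomorphic, with $|\omega_j|\le Cj^3$, on a complex neighbourhood of any compact set.
* **(K2)** $\Psi(R_{y\mathbf j}z)(x)=\Psi(z)(x+y)$ and $\Psi(Jz)(x)=\Psi(z)(-x)$. For the second identity see [17, Addendum to Theorem 1.1].
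* **(K3)** The potentials $\Psi(R_\theta z)$ all give $-\partial_x^2+u$ the same periodic spectrum, and $|z_j|$ is locally bounded by a constant times the length of the $j$th gap [18, Theorem 7.3]. By the gap asymptotics of the Mathieu equation [1], $z^a=\Phi(u^a)$ therefore satisfies $|z^a_j|\le(C/j^2)^j$ for $j\ge1$.

We write $\omega(a)=\omega(z^a)$. For finitely supported integer vectors $k=(k_1,k_2,\dots)$, let
$$|k|=\sum_j j|k_j|,\qquad \Sigma_L(k)=\sum_{j\le L^{0.995},\ k_j\ne0}j .$$
There are at most $e^{C\sqrt L}$ vectors with $|k|\le L$, by the usual bound for partitions.

**Non-resonance condition.** We call $a\ne0$ *non-resonant* if there are $C$ and $L_0$ such that
$$|k\cdot\omega(a)|\ge\exp\Big(-C\sqrt{L\,\Sigma_L(k)}-L^{0.997}\Big)\qquad\text{for }L\ge L_0,\ 0<|k|\le L.\tag{3}$$

**Theorem 1.** *Let $a$ be non-resonant. There are $\sigma,C>0$ such that the following holds for every $r$ and all $N\ge N_0(r)$, along the exact ($\tau=0$) or numerical ($0<\tau<1$) solution of (1)–(2), for*
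$$0\le t\le N^r.$$

*(a) $E_m(t)\le CN^{-3}\big(e^{-\sigma m}+N^{-r}\big)$ for $0<m<N$.*

*(b) There is a potential $u(t)$, isospectral to $u^a$, whose Fourier coefficients satisfy $\big|E_m(t)/E_1(0)-|\hat u_m(t)|^2/a^2\big|\le C/N$ for $0<m<N$.*

*(c) For every $\eta>0$ there is $T_\eta$, independent of $r$ and $N$, with the following property. For $N\ge N_0(r,\eta)$, every subinterval of $[0,N^r]$ of length $T_\eta N^3$ contains a time at which $|E_1(t)-E_1(0)|+\sum_{m\ge2}E_m(t)\le\eta E_1(0)$.*

**Theorem 2.** *Almost every $a\in\mathbb R$ is non-resonant. Hence Theorem 1 holds for almost every amplitude $A$.*

**Remark.** The exceptional set does not depend on $N$, on $r$, or on the terms of $F$ beyond the quadratic one. In particular, the chain need not be close to the Toda chain to any higher order. For almost every $A$, the time to equipartition is not bounded by any power of $N$. We make no claim for the exceptional amplitudes, or for fixed energy per particle.

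## 3 Modulated Fourier expansions: Proof of Theorem 1

### 3.1 Rescaling and norms

Let
$$h=\pi/N,\qquad \varepsilon=h^2,\qquad d=\frac{1-\tau^2}{24},\qquad c=-\frac{6d}\alpha .$$
Define $w(t,x_n)=h^{-2}(q_{n+1}-q_n)(t/h)$ at $x_n=(n+\frac12)h$, and write $w=\sum_{0<m<N}w_m\cos mx$. The new time runs over $\mathbb I=\mathbb R$ or $\mathbb I=\tau h\mathbb Z$. By $\delta$ and $\delta^2$ we denote the first and second time derivatives, or the central differences of Section 2.2 with step $\tau h$. Let $\Lambda$ multiply the $m$th mode by $\Lambda_m=\frac2h\sin\frac{|m|h}2$. Then
$$\delta^2w+\Lambda^2\varepsilon^{-1}F(\varepsilon w)=0,\qquad w(0)=2c\Lambda_1u^a,\qquad\delta w(0)=0,\tag{4}$$
$$E_m=\tfrac14Nh^4\big(w_m^2+(\delta w_m/\Lambda_m)^2\big).\tag{5}$$
The Riemann invariant $\mathcal R[w]=(w+\partial_x^{-1}\delta w)/(2c)$ has the Fourier coefficients $(w_m-i\,\delta w_m/m)/(4c)$ for $m\ge1$.

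On the grid, $\|\cdot\|$ is the Euclidean norm of the cosine coefficients. For functions and sequences we put
$$\|u\|_\sigma^2=\sum_m(1+m^2)e^{2\sigma|m|}|\hat u_m|^2,\qquad \|z\|_\sigma^2=\sum_{j\ge1}j^2e^{2\sigma j}\max(|z_j|,|z_{-j}|)^2 .$$
The first is an algebra norm up to a constant.

We fix a large integer $P$ and let $G(w)=w+\varepsilon\alpha w^2+\cdots$ be the Taylor polynomial of degree $P$ of $\varepsilon^{-1}F(\varepsilon w)$. We write $X\lesssim Y$ for an inequality up to a factor independent of $h$. We write $X\prec Y$ if $|X|\le h^{-\eta}Y$ for every $\eta>0$ and all $h\le h_0(\eta,P)$.

### 3.2 The expansion and its stability

**Theorem 3.** *Let $a$ be non-resonant. There is $s>0$, independent of $P$, such that for small $h$ there are real frequencies $\Omega_j=j-d\varepsilon\omega^h_j$, with $\omega^h_j-\omega_j(a)\prec\varepsilon$, and a real function*
$$\tilde w(t,x)=\sum_{|m|,|k|\lesssim\log N}w_{m,k}\,e^{i(k\cdot\Omega)t}e^{imx},$$
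*even in $t$ and $x$ and of mean zero in $x$, with the following properties for all $t$.*

*(i) $\sum|w_{m,k}|e^{s(|m|+|k|)/2}\prec1$.*

*(ii) $\|\delta^2\tilde w+\Lambda^2G(\tilde w)\|_0\prec h^P$ and $\|\tilde w(0)-w(0)\|_0\prec h^P$.*

*(iii) $\mathcal R[\tilde w](t)=\Psi(R_{t\Omega}z^a)+\rho_1+\rho_2$, where $\|\Psi(R_{t\Omega}z^a)\|_s\le C$, $\|\rho_1\|_s\prec\varepsilon$ and $\|\rho_2\|_0\prec h^P$.*

*(iv) Let $\beta=G'(\tilde w)-1$, and let $\mathcal L=\delta^2+\Lambda(1+\beta)\Lambda$ on the grid. For $t_0\in\mathbb I$ and $0<m<N$ there is a real $Y$ with $Y(t_0)=0$, $\delta Y(t_0)=\cos mx$ and*
$$\|Y(t)\|+\|\delta Y(t)\|+h^{3-P}\|\mathcal LY(t)\|\prec e^{2sm}(1+|t-t_0|).$$

**Theorem 4.** *For every integer $r\ge1$ there is $C_r$, independent of $P$, such that the following holds for $P\ge C_r$ and small $h$. If $\mathcal Ly=g$ and $y(0)=\delta y(0)=0$, then*
$$\sup_{[0,T]}(\|y\|+\|\delta y\|)\le h^{-C_r}\sup_{[0,T]}\|g\|\qquad\text{for }T\le h^{-r}.$$

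### 3.3 From the expansion to the solution: Proof of Theorem 1

Let $y=\Lambda^{-1}\big(w-\tilde w-(w-\tilde w)(0)\big)$. It has zero initial values. As long as $\|y\|\le h^2$, equation (4), Theorem 3(ii) and Taylor's formula give
$$\|\mathcal Ly\|\prec h^{P-2}+h^{-C_0}\|y\|^2$$
with an absolute constant $C_0$. Since $C_r$ does not depend on $P$, Theorem 4 and continuity (induction over the time steps if $\tau>0$) yield, for large $P$,
$$\|y\|+\|\delta y\|\le h^{P/2}\qquad\text{on }[0,h^{-r}].$$
As $r$ is arbitrary, this covers the interval of Theorem 1. Now (5) and Theorem 3(iii) give (a). They also give (b), because $m/\Lambda_m=1+O(h^2m^2)$. Translations do not change $|\hat u_m|$, so by (K2) we may take
$$u(t)=\Psi(R_{-d\varepsilon t\omega^h}z^a).$$

For (c), note that $\Psi(R_\theta z^a)$ is as close to $u^a$ as we wish once a sufficiently large finite number $n$ of the angles $\theta_1,\dots,\theta_n$ are close to $0$ modulo $2\pi$. By (3), the numbers $\omega_1(a),\dots,\omega_n(a)$ are rationally independent. By Kronecker's theorem, a segment of fixed length in this direction is as dense in $\mathbb T^n$ as we wish. The same holds for all its translates and, for large $N$, for the direction $\omega^h$ and for discrete times. The variable $d\varepsilon t$ equals $dh^3$ times the original time. Thus (c) follows from (a) and (b). ∎

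## 4 Construction of the expansion: Proof of Theorem 3

We construct a family of approximate solutions $W(R_{t\Omega(z)}z)$ for $z$ near the compact torus $\mathcal T=\{R_\theta z^a\}$.

### 4.1 Domains and harmonics

Choose $\varrho_0>0$ such that $\Psi$, $(d\Psi)^{-1}$ and $j^{-3}\omega_j$ are holomorphic and bounded on the complex $4\varrho_0$-neighbourhood of $\mathcal T$ in $\|\cdot\|_0$. We also require this of $\Phi$ on a uniform neighbourhood of the image. Choose $s>0$ such that
$$\|R_{i\varphi}z^a-z^a\|_0\le\varrho_0/4\qquad\text{whenever }|\varphi_j|\le sj\text{ for all }j.$$
By (K2), the shifts $x\mapsto x\pm is$ correspond to $R_{\pm is\mathbf j}$. Hence $\Psi$ and $(d\Psi)^{-1}$ are also bounded with respect to $\|\cdot\|_s$ on the $2\varrho_0$-neighbourhood of $\mathcal T$ in that norm, and so is $\Phi$ near its image.

Let $L=\lceil(2P+2)s^{-1}\log(1/h)\rceil$, and let $P_L$ be the projection onto the space $\mathbb C^{2L}$ of sequences supported in $|j|\le L$. Put
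$$\mathcal U_\sigma=\{z\in\mathbb C^{2L}:\operatorname{dist}_\sigma(z,\mathcal T)<\varrho\}\quad(\sigma=0,s),\qquad\mathcal V=\{z\in\mathbb C^{2L}:\operatorname{dist}_s(z,\mathcal T)<h\}.$$
The radius $\varrho\in[\varrho_0/2,\varrho_0]$ will be reduced slightly a finite number of times. For holomorphic $f$ on $\mathcal U_0$, the notation $f=\mathcal O(\varepsilon^n)$ means that $\sup_{\mathcal U_\sigma}\|f\|_\sigma\prec\varepsilon^n$ for both $\sigma=0$ and $\sigma=s$.

The harmonics of $f$ are $f_k(z)=\int f(R_\theta z)e^{-ik\cdot\theta}\,d\theta$, with the normalized measure on $\mathbb T^L$. They obey the same bounds as $f$. We use the following terms.

* $f$ is of *finite type* if only $|k|,|m|\lesssim L$ occur, where $m$ is the Fourier index in $x$. There are $\prec1$ such pairs. So any multiplier in $(m,k)$ of size $\prec1$ preserves the bounds.
* $f$ is *equivariant* if only $m=k\cdot\mathbf j\ne0$ occurs. By (K2), $\Psi$ is equivariant.
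* $f$ is *negligible* if $\sum_k(1+|k|)^C\|f_k\|_0\prec h^P$ on $\mathcal V$ for every $C$.
* $k$ is *admissible* if $|k|\le L$ and the indices $j\le L^{0.996}$ with $k_j\ne0$ have sum at most $L/\sqrt{\log L}$. The projection onto the admissible harmonics is $\Pi$.

**Lemma 5.** *If $f=\mathcal O(1)$, then $\|f_k\|_0\prec e^{-s|k|}$ on $\mathcal V$, and $f-\Pi f$ is negligible.*

*Proof.* We have $f_k(R_{i\varphi}z)=e^{-k\cdot\varphi}f_k(z)$ as long as the complex rotation stays in $\mathcal U_0$. For $z\in\mathcal V$, the choice $\varphi_j=-sj\operatorname{sign}k_j$ is allowed. It gives the first claim, and shows that the harmonics with $|k|>L$ are negligible.

If $|k|\le L$ is not admissible, take instead $\varphi_j=-\frac1{10}j\log L\,\operatorname{sign}k_j$ for $L^{1/3}<j\le L^{0.996}$, and $\varphi_j=0$ otherwise. The rotated components are bounded by $e^{|\varphi_j|}(|z^a_j|+h)$. By (K3), and since $|\varphi_j|=o(\log(1/h))$, we stay in $\mathcal U_0$. This gives $\|f_k\|_0\prec\exp(-L\sqrt{\log L}/20)$. ∎

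Consequently, negligible functions remain negligible after multiplication by $\mathcal O(1)$ functions or operators. They also remain negligible after differentiation in $x$ if they are equivariant or of finite type.

Let $e_j$ be the unit vectors, $e_{-j}=-e_j$ and $\omega_{-j}=-\omega_j$. Suppose that $k\ne0$ is admissible, or differs from an admissible vector by one $e_j$ with $|j|\le L$. Then $\Sigma_{2L}(k)=o(L)$, so (3) gives $1/|k\cdot\omega(a)|\prec1$. Therefore
$$\iota_k(z)=\frac1{k\cdot\omega(a)}\sum_{n=0}^P\Big(1-\frac{k\cdot\omega(z)}{k\cdot\omega(a)}\Big)^n$$
satisfies
$$\iota_k=\mathcal O(1),\qquad 1-\iota_k\,k\cdot\omega(z)\prec h^{P+1}\quad\text{on }\mathcal V.\tag{6}$$

### 4.2 The linearized KdV equation

For a rotation invariant vector $\gamma(z)$, let $D_\gamma$ multiply the $k$th harmonic by $ik\cdot\gamma(z)$. Primes denote $x$-derivatives. By (K1),
$$D_\omega\Psi+\Psi'''-6\Psi\Psi'=0.\tag{7}$$
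All functions below are real at real points, that is, where $z_{-j}=\bar z_j$. Rotation invariant functions are invariant under $J$: at real points $Jz$ is a rotation of $z$, and the identity theorem applies.

**Lemma 6.** *Let $f=\mathcal O(1)$ be equivariant with $f(Jz)(x)=-f(z)(-x)$. There are an equivariant $V=\Pi V=\mathcal O(1)$ with $V(Jz)(x)=V(z)(-x)$, and real rotation invariant $\gamma_1,\dots,\gamma_L=\mathcal O(1)$, such that*
$$D_\omega V+V'''-6(\Psi V)'+D_\gamma\Psi-f\quad\text{is negligible.}$$

*Proof.* Put $g=\Pi\big((d\Psi)^{-1}f\big)$. The component $g_j$ has only harmonics with $k\cdot\mathbf j=j$, so $g$ takes values in $\mathbb C^{2L}$. Moreover $g(Jz)=-Jg(z)$. We set $V=\Pi(d\Psi\,y)$. Differentiating (7) in $z$ shows that it suffices to solve, up to negligible terms,
$$(D_\omega-i\omega_j)y_j-iz_j\,d\omega_j[y]+i\gamma_jz_j=g_j,\qquad\gamma_{-j}=-\gamma_j.\tag{8}$$

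(a) We divide the resonant harmonic $g_{j,e_j}$ by $z_j$. If $z\in\mathcal U_0$ and $z_j=0$, then multiplying $z_{-j}$ by any $\mu$ with $|\mu|\le1$ keeps the point in $\mathcal U_0$, by the choice of the norm. As a holomorphic function of $\mu$, the harmonic is homogeneous of degree $-1$. It therefore vanishes. So $\gamma_j=g_{j,e_j}/(iz_j)$ is holomorphic.

After reducing $\varrho$, each point is the centre of a disc in the variable $z_j$, of radius $\gtrsim1/L$, that lies in the previous domain. The maximum principle gives $\gamma_j=\mathcal O(1)$. The function $\gamma_j$ is rotation invariant. The relation $g\circ J=-Jg$ gives $\gamma_{-j}=-\gamma_j$, and reality of $g$ then shows that $\gamma_j$ is real.

(b) Put $y_j^\circ=-i\sum_{k\ne e_j}\iota_{k-e_j}g_{j,k}$ and $\psi_j=d\omega_j[y^\circ]$. The derivative $\partial\omega_j/\partial z_l$ has only the harmonic $-e_l$, and $y_l^\circ$ has no harmonic $e_l$. So $\psi_j$ has no zero harmonic. Define
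$$\phi_j=-i\sum_{k\ne0\text{ admissible}}\iota_k\psi_{j,k},\qquad y_j=y_j^\circ+i\phi_jz_j .$$
The added vector is tangent to the rotation orbit, so $d\omega_j[y]=\psi_j$. Now (8) follows from (6) and Lemma 5. Since $\iota_{-k}=-\iota_k$, the formulas give $y\circ J=Jy$, which is the stated symmetry of $V$. ∎

### 4.3 Construction of the modulation functions

We look for $W$ of finite type, even and of mean zero in $x$, with $W\circ J=W$. We also look for $\Omega=\mathbf j-d\varepsilon(\omega+\nu)$ with $\nu=\mathcal O(\varepsilon)$ real and rotation invariant. For real $z$, the function
$$w(t;z)=W(R_{t\Omega(z)}z)$$
has the defect $\mathcal E(R_{t\Omega}z)$, where
$$\mathcal E=\delta_\Omega^2W+\Lambda^2G(W).$$
Here $\delta^2_\Omega$ multiplies the $k$th harmonic by the symbol of $\delta^2$ at the frequency $k\cdot\Omega(z)$. On functions of finite type,
$$\delta^2_\Omega=D_\Omega^2+\tfrac1{12}\tau^2\varepsilon D_\Omega^4+\mathcal O(\varepsilon^2),\qquad-\Lambda^2=\partial_x^2+\tfrac1{12}\varepsilon\partial_x^4+\mathcal O(\varepsilon^2).$$
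The leading operator $D_{\mathbf j}^2-\partial_x^2$ has the integer symbol $m^2-(k\cdot\mathbf j)^2$. We call terms with $m=\pm k\cdot\mathbf j$ *resonant*.

Write $V^e(x)=V(x)+V(-x)$. The resonant part of an even function of mean zero is $V^e$ with an equivariant $V$. If $U$ and $V$ are equivariant, then $U(x)V(-x)$ has no resonant part, because both factors have mean zero.

We start with $W_0=cU^e$, $U=\Pi\Psi$ and $\nu=0$. Since $\alpha c=-6d$, the resonant part of the defect is
$$-2dc\,\varepsilon\,\big(\partial_x[D_\omega U+U'''-6UU']\big)^e+\mathcal O(\varepsilon^2).$$
The bracket is negligible by (7) and Lemma 5. So the following statement holds for $n=1$:
$$W=W_0+\mathcal O(\varepsilon),\qquad\mathcal E=\varepsilon^nA+\varepsilon^{n+1}B+\text{negligible}.\tag{9}$$
Here $A,B=\mathcal O(1)$ are of finite type and have the symmetries of $W$, and $A$ has no resonant part.

Assume (9) for some $n\ge1$. Adding $-\varepsilon^n(D_{\mathbf j}^2-\partial_x^2)^{-1}A$ to $W$ gives $\mathcal E=\varepsilon^{n+1}B_1+\text{negligible}$, with $B_1=\mathcal O(1)$. Write the resonant part of $B_1$ as $2dc\,(f')^e$ with equivariant $f$. The symmetries of $B_1$ show that $f$ satisfies the assumptions of Lemma 6.

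Now add $\varepsilon^ncV^e$ to $W$ and $\varepsilon^n\gamma$ to $\nu$. The non-resonant part of $\mathcal E$ changes by $\mathcal O(\varepsilon^{n+1})$. The resonant part changes by
$$-2dc\,\varepsilon^{n+1}\big(\partial_x[D_\omega V+V'''-6(UV)'+D_\gamma U]\big)^e+\mathcal O(\varepsilon^{n+2}).$$
The bracket equals $f$ up to a negligible term. This proves (9) for $n+1$. After $P$ steps,
$$\|\mathcal E\|_0\prec h^P\quad\text{on }\mathcal V.\tag{10}$$

### 4.4 Initial values and linearized solutions

Let $\Gamma(z)=\mathcal R[w(\cdot\,;z)](0)$. It is given by a multiplier acting on $W$, and $\Gamma=U+\mathcal O(\varepsilon)$. Put $\tilde\Gamma=\Gamma+\Psi-U$. Then $\tilde\Gamma=\Psi+\mathcal O(\varepsilon)$, and $\tilde\Gamma-\Gamma$ is negligible. Therefore
$$\Theta=P_L\Phi\circ\tilde\Gamma=\mathrm{id}+\mathcal O(\varepsilon).$$
By Cauchy's estimates and the contraction principle, $\Theta(z^0)=P_L\Phi(\Lambda_1u^a)$ has a locally unique solution, with $\|z^0-z^a\|_s\prec\varepsilon$. By uniqueness, $z^0$ is real and $Jz^0=z^0$.

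The difference $\Phi(\tilde\Gamma(z^0))-\Phi(\Lambda_1u^a)$ is bounded in $\|\cdot\|_s$ and supported in $|j|>L$. Its norm $\|\cdot\|_0$ is thus $\lesssim e^{-sL}\le h^P$. Hence
$$\|\Gamma(z^0)-\Lambda_1u^a\|_0\prec h^P.$$

Set $\tilde w(t)=w(t;z^0)$ and $\omega^h=(\omega+\nu)(z^0)$, with $\omega_j^h=\omega_j(a)$ for $j>L$. The function $\tilde w$ is even in $t$, because $W\circ J=W$. The orbit $z(t)=R_{t\Omega}z^0$ stays at distance $\prec\varepsilon$ from $\mathcal T$ in $\|\cdot\|_s$. Property (i) follows from $W=\mathcal O(1)$ and Lemma 5. Property (ii) follows from (10) and the last display, and (iii) from $\mathcal R[\tilde w](t)=\Gamma(z(t))$.

For (iv), let $v=\Lambda_m\sin(mx)/(2cm)$. This is the Riemann invariant of the initial values $(0,\Lambda_m\cos mx)$. At the point $z(t_0)$, put
$$\zeta=(d\Theta)^{-1}P_L\,d\Phi\,v,$$
where $d\Phi$ is evaluated at $\tilde\Gamma(z(t_0))$. Then $\|\zeta\|_s\lesssim e^{2sm}$. The argument just used, together with Cauchy's estimate on $\mathcal V$, gives $\|d\Gamma\,\zeta-v\|_0\prec h^{P-1}e^{2sm}$.

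Let $Y$ be $\Lambda^{-1}$ applied to the derivative of $w(t-t_0;z)$ at $z=z(t_0)$ in the direction $\zeta$. The derivative of $R_{(t-t_0)\Omega(z)}z$ has norm $\prec(1+|t-t_0|)\|\zeta\|_s$. This gives the bounds for $Y$ and $\delta Y$. With Cauchy's estimate applied to (10), it also gives $\|\mathcal LY\|\prec h^{P-1}e^{2sm}(1+|t-t_0|)$. The values of $Y$ and $\delta Y$ at $t_0$ are correct up to $\prec h^{P-1}e^{2sm}$. We make them exact by adding a function affine in $t$, which costs at most a factor $h^{-2}$ in the defect. ∎

## 5 Stability of the expansion: Proof of Theorem 4

The low modes will be controlled by Theorem 3(iv). For the high modes we use a positivity argument in the time frequency, which involves no small divisors.

Let $\mathcal H=L^2(\mathbb I;\mathbb C^{N-1})$, with sums weighted by $\tau h$ if $\tau>0$. In this section $\|\cdot\|$ also denotes its norm. For $h^r\le\kappa\le1$ consider $\mathcal L_\kappa=e^{-\kappa t}\mathcal Le^{\kappa t}$. Its domain $\mathcal H^2$ is the Sobolev space $H^2$ if $\tau=0$, and $\mathcal H$ otherwise. In terms of the time frequency $\lambda$ and the mode $m$, we have $\mathcal L_\kappa=p+\Lambda\beta\Lambda$ with
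$$p(\lambda,m)=\Lambda_m^2-\frac{2-2\cos(\tau h(\lambda-i\kappa))}{(\tau h)^2},\qquad|\lambda|\le\lambda_*=\frac\pi{\tau h}.$$
For $\tau=0$ we take the limit and omit all conditions involving $\lambda_*$.

**Lemma 7.** *There is $C$, depending only on $r$, such that $\|v\|\le h^{-C}\|\mathcal L_\kappa v\|$ for all $v\in\mathcal H^2$, provided $P$ is large and $h$ is small.*

*Proof.* Let $f=\mathcal L_\kappa v$ and
$$R=r+3,\qquad M=20(R+1),\qquad B=4(R+1)s^{-1}\log(1/h).$$
By Theorem 3(i), the coefficients of $\beta$ satisfy $\sum|\beta_{m,k}|e^{s(|m|+|k|)/2}\prec\varepsilon$. Let $\beta^\flat$ consist of the terms with $|m|+|k|\le B/2$. It is real, has size $\prec\varepsilon$, and shifts $\lambda$ and $m$ by at most $B$. Moreover, $f^\flat=(p+\Lambda\beta^\flat\Lambda)v$ satisfies $\|f^\flat-f\|\le h^R\|v\|$.

(a) *Elliptic region.* For $0\le i\le R$, let $Z_i$ be the projection onto
$$\{|\lambda|\le(i+1)B,\ m\ge(M-i)B\}\ \cup\ \{\lambda_*-|\lambda|\le(i+1)B\}.$$
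On this set $|p|\gtrsim\Lambda_m^2$. For the first part this follows from $\Lambda_m\ge2m/\pi$, and for the second from $\tau<1$. Since $Z_i\beta^\flat=Z_i\beta^\flat Z_{i+1}$, we get
$$\|\Lambda Z_iv\|\lesssim\|f^\flat\|+h\|\Lambda Z_{i+1}v\|,\qquad\text{hence}\qquad\|Z_0v\|\lesssim\|f^\flat\|+h^{R-1}\|v\|.$$
Let $v_e$ be the part of $v$ with $\lambda$ within $B$ of $0$ or $\pm\lambda_*$, and let $v_{\rm low}$ be the part with $m\le MB$. Then $\|v_e\|\le\|Z_0v\|+\|v_{\rm low}\|$.

(b) *Positivity.* Let $v_\pm$ be the parts of $v$ with $\pm\lambda>0$. The function
$$\operatorname{Im}p=2\sin(\tau h\lambda)\sinh(\tau h\kappa)/(\tau h)^2$$
has the sign of $\lambda$, and its modulus is $\gtrsim\kappa$ on the frequency support of $v-v_e$. Take the imaginary part of $\langle f^\flat,v_\pm\rangle$. The term $\langle\Lambda\beta^\flat\Lambda v_\pm,v_\pm\rangle$ is real, and $\langle\Lambda\beta^\flat\Lambda v_\mp,v_\pm\rangle$ involves only $v_e$. Thus
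$$\kappa\|v-v_e\|^2\lesssim\|f^\flat\|\,\|v\|+h^{-2}\|v_e\|^2.$$
Combined with (a), this gives $\|v\|\lesssim h^{-r-1}(\|f\|+h^{R-1}\|v\|+\|v_{\rm low}\|)$. By the choice of $R$,
$$\|v\|\lesssim h^{-r-1}(\|f\|+\|v_{\rm low}\|).\tag{11}$$

(c) *Low modes.* Apply Green's identity on $(-\infty,t_0]$ to $y=e^{\kappa t}v$ and the function $Y$ of Theorem 3(iv). For $\tau>0$ we use the trapezoidal sum. The boundary term is $\langle\delta y,Y\rangle-\langle y,\delta Y\rangle=-y_m(t_0)$. Therefore
$$|v_m(t_0)|\prec e^{2sm}\int_{t\le t_0}(1+t_0-t)\,e^{-\kappa(t_0-t)}\big(\|f(t)\|+h^{P-3}\|v(t)\|\big)\,dt .$$
Young's inequality gives
$$\|v_{\rm low}\|\prec h^{-8M(R+1)-2r}\big(\|f\|+h^{P-3}\|v\|\big).$$
The first exponent does not depend on $P$. For large $P$, the last term is therefore absorbed in (11). ∎

It remains to show that $\mathcal L_\kappa$ has a causal inverse, that is, one which preserves vanishing for $t\le t_0$ for every $t_0$.

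For $\beta=0$, the causal Green's function of the $m$th mode is bounded by $\Lambda_m^{-1}(1-\tau^2)^{-1/2}$. Since $\|\beta\|_\infty\prec h^2$ and $\Lambda_m\le2/h$, a Neumann series gives a causal inverse for $\kappa=1$.

Suppose that $\mathcal L_\kappa$ has a causal inverse. By Lemma 7 and the equation, its norm from $\mathcal H$ to $\mathcal H^2$ is bounded uniformly in $\kappa\in[h^r,1]$. Hence
$$\mathcal L_{\kappa'}^{-1}=\mathcal L_\kappa^{-1}\sum_{n\ge0}\big((\mathcal L_\kappa-\mathcal L_{\kappa'})\mathcal L_\kappa^{-1}\big)^n$$
converges if $|\kappa-\kappa'|$ is below a bound independent of $\kappa$. Its terms are causal: for $\tau>0$, the difference of the operators looks one step ahead, while $\mathcal L_\kappa^{-1}$ has a delay of one step. In finitely many steps we reach $\kappa=h^r$.

Now extend $g$ by zero outside $[0,T]$, and halve $g(0)$ if $\tau>0$. The causal solution agrees with $y$ on $[0,T]$, and also at the next time step if $\tau>0$. There $e^{\kappa t}\lesssim1$. Lemma 7 bounds it in $L^2$. The equation and Sobolev's inequality, or the trivial bound for sums, turn this into the pointwise bound of Theorem 4, at the cost of a further power of $h$ that depends only on $r$. ∎

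## 6 Non-resonance: Proof of Theorem 2

We first show that $k\cdot\omega(a)$ cannot be too small as a function of $a$. Its Taylor coefficients in $b=a^2$ are rational, and we find a non-zero one by exhibiting a prime in its denominator. We then pass from this to almost every value of $a$. In this section, $\lesssim$ is uniform in $L$ and $k$, and $v_p$ is the $p$-adic valuation.

### 6.1 A series for the frequencies

Let $\Delta$ be the discriminant of $-\partial_x^2+u$. For $l\ge1$, define $\eta_l\ge0$ by letting $\cosh\pi\eta_l$ be the maximum of $|\Delta|/2$ over the $l$th gap. Put $\eta_{-l}=\eta_l$ and $y_l=-\eta_l^2/4$. Each $y_l$ is analytic in $u$ near $0$.

For finite-gap potentials of mean zero we use the classical description of the frequencies as periods of the quasi-energy [8], written in the conformal coordinate of Marchenko and Ostrovskii [19]. Let $\zeta$ be twice the quasi-momentum, so that $\cos\pi\zeta=\Delta/2$. Then twice the quasi-energy is an odd function $Q(\zeta)$ with the following properties. It is holomorphic off the slits $[l-i\eta_l,l+i\eta_l]$, $l\ne0$, continuous up to each side of them, and real on the real axis. Moreover,
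$$Q(\zeta)=\zeta^3+O(1/\zeta),\qquad\operatorname{Re}Q=\omega_l\ \text{ on the $l$th slit}.$$
For a closed gap this reads $\omega_l=Q(l)$, by continuity.

**Lemma 8.** *The Taylor series of $\omega_n(a)$ is obtained by inserting the series $y_l(b)=y_l(u^a)$ into*
$$\omega_n=n^3+6ny_n-\sum_{l\ne0,n}\frac{6l\,y_l^2}{(n-l)^2}+(\text{terms of degree}\ge3\text{ in }y).\tag{12}$$
*Every term after $n^3$ is an integer multiple of a product*
$$y_n^{i_0}\prod_{\nu\ge1}\frac{y_{l_\nu}^{i_\nu}}{(l_{\nu-1}-l_\nu)^{d_\nu}},\qquad l_0=n,$$
*with $i_\nu\ge2$ for $\nu\ge1$, with $\sum d_\nu\le2\sum i_\nu$, and with $d_1\le2i_1$ if $i_0=0$. If $y_l=0$ for $|l|>M$, the series converges for $|y_l|\le c_0$, an absolute constant, and its sum is $O((M+n)^3)$.*

*Proof.* For a finite-gap potential write $Q=\zeta^3+\sum_lQ_l$, where $Q_l$ is holomorphic off the $l$th slit and vanishes at infinity. Expand $(Q-Q_l)(l+w)=\sum_ie_{l,i}w^i$.

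Let $\phi$ be the solution of $w=\phi^{-1}+y_l\phi$ that vanishes at infinity. Then $\phi\in w^{-1}\mathbb Z[[y_l/w^2]]$. On the slit we have $w=i\eta_l\cos\vartheta$ and $\operatorname{Re}(y_l^j\phi^{2j})=\cos2j\vartheta$. Expanding the condition $\operatorname{Re}Q=\omega_l$ in $\vartheta$ gives
$$\omega_l=\sum_{i\ge0}\binom{2i}iy_l^ie_{l,2i},\qquad Q_l(l+w)=-2\sum_{i\ge j\ge1}\binom{2i}{i-j}y_l^{i+j}e_{l,2i}\,\phi^{2j}.$$
For small $y$ and $|w|\ge\frac34$, the last expression is bounded by $C|y_l|^2|w|^{-2}$ times the supremum of $Q-Q_l$ on the disc $|\zeta-l|\le\frac14$. So this linear system is a contraction. Iterating it from $\zeta^3$ gives (12) and the form of the terms. The bound on $\sum d_\nu$ follows from homogeneity, with $y$ of weight two.

Finally, (K2) shows that the Taylor coefficients of $z^a$ of order at most $M$ are supported in $|j|\le M$. Thus $u^a$ differs from the finite-gap potential $\Psi(P_Mz^a)$ by $O(a^{M+1})$, and so do the corresponding $\omega_n$ and $y_l$. Since $M$ is arbitrary and $y_l=O(b^{|l|})$ by Lemma 9(a) below, the claim follows. ∎

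### 6.2 The slits of the Mathieu potential

**Lemma 9.** *Let $l\ge1$. The series $y_l(b)$ has rational coefficients and the following properties, with absolute constants.*

*(a) $y_l=-b^l/\big(l^2((l-1)!)^4\big)+O(b^{l+1})$, and $y_l$ is holomorphic with $|y_l|\le c_0/2$ for $|b|\le(2l)^{-C}$.*

*(b) For $l\le m$, the series $y_l\big(((2m)!)^Cb\big)$ has integer coefficients up to order $m$.*

*(c) For an odd prime $p$, the coefficients of order less than $p$ are $p$-integral.*

*(d) Let $l\le E$, $0\le i\le E$, and let $p>10E$ be prime. The coefficient of $b^{p+i}$ has valuation at least $-2-2i/l$, with equality if $l$ divides $i$.*

*Proof.* A Floquet solution $\sum_jc_je^{i(l/2+\mu+j)x}$ with spectral parameter $l^2/4+\xi$ satisfies
$$d_jc_j=a(c_{j-1}+c_{j+1}),\qquad d_j(\mu)=\xi-(\mu+j)(\mu+j+l).$$
Note that $d_{-l-j}(\mu)=d_j(-\mu)$. For small $\xi,\mu,b$ we eliminate all $c_j$ with $j\ne0,-l$. Put
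$$K(\mu)=\cfrac{b}{d_1-\cfrac{b}{d_2-\cdots}},\qquad M(\mu)=d_0-K(\mu)-\cfrac{b}{d_{-1}-\cfrac{b}{\cdots-b/d_{1-l}}},$$
where the last term is absent for $l=1$. Let $D$ be the determinant of the block $-l<j<0$. It is even in $\mu$, and its constant term is $((l-1)!)^2$. The remaining $2\times2$ system is solvable when
$$\mathcal P:=M(\mu)M(-\mu)-b^lD^{-2}=0 .$$
This is a function of $\xi$, $v=\mu^2$ and $b$, equal to $(\xi-v)^2-l^2v$ for $b=0$.

The number $y_l$ is the extremal value of $v$ in the gap. It is thus determined by $\mathcal P=\partial_\xi\mathcal P=0$. The Jacobian of these equations with respect to $(v,\xi)$ at the origin is $-2l^2$.

If $b^l$ in $\mathcal P$ is treated as an independent variable, then $v$ vanishes with it. So $y_l$ is $b^l$ times a power series, and linearization gives the leading term in (a). The function $\mathcal P$ is holomorphic and $O(l^C)$ on a fixed polydisc, so the implicit function theorem gives the rest of (a).

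The continued fraction $K$ involves $d_j$ only from order $b^j$ on. Up to order $m$ in $b$, the coefficient of $\xi^{i_1}\mu^{i_2}b^{i_3}$ in $\mathcal P$ therefore has a denominator dividing $((2m)!)^{2(i_1+i_2+2i_3)}$. Rescale $\xi$ and $v$ by a fixed large power of $(2m)!$, and $b$ by its square. The equations become a fixed point problem over $\mathbb Z$, which gives (b).

For $l<p$, the first $d_j$ whose constant term is divisible by $p$ is $d_{p-l}$. Together with the factor $b^l$, this gives (c). For $l\ge p$, (c) is trivial.

We turn to (d). A superscript $\circ$ denotes the quantities obtained by truncating $K$ after $d_{p-l-1}$. They are power series over $\mathbb Z_p$, so the substitution $\mu\mapsto\mu+p$ is allowed in them. Let $D_1$ be the determinant of the block $1\le j<p-l$, which is a unit.

By the Schur complement formula, $K-K^\circ=b^{p-l}D_1^{-2}\,\mathcal G$. Here $\mathcal G$ is the diagonal entry at $j=p-l$ of the inverse of the matrix on $j\ge1$. Since $d_{j+p}(\mu)=d_j(\mu+p)$, eliminating all indices except $p-l$ and $p$ reproduces the $2\times2$ system above, with $\mu+p$ in place of $\mu$. Hence
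$$\mathcal G\equiv M^\circ(\mu+p)/\mathcal P^\circ(\mu+p)\pmod{b^{p-l}} .$$
Let $(\xi^\circ,y^\circ)$ be the critical point of the truncated problem. First-order perturbation of the critical value gives, modulo $b^{p-l}$,
$$\frac{y_l-y^\circ}{b^{p-l}}\equiv\frac1{\partial_v\mathcal P^\circ}\sum_{\mu=\pm\sqrt{y^\circ}}\frac{M^\circ(\mu+p)\,M^\circ(-\mu)}{D_1(\mu)^2\,\mathcal P^\circ(\mu+p)},\qquad\xi=\xi^\circ.\tag{13}$$

After adjoining $\sqrt{-1}$, each $\mu=\pm\sqrt{y^\circ}$ is $a^l$ times a unit. Give the series $\sum c_ia^i$ the weight $\inf_i(v_p(c_i)+i/l)$, so that $p$ and $\mu$ both have weight one. We write $\approx$ for equality up to terms of higher weight.

Split $M^\circ=M_0(\xi,v)+\mu M_1(\xi,v)$. Then $M_1\approx-l$, and $\partial_\xi M_0$ is a unit. The equation $\partial_\xi\mathcal P^\circ=0$ shows that $M_0(\xi^\circ,y^\circ)$ is divisible by $b^l$, so it has weight at least two. Also, $\mathcal P^\circ$ vanishes at $v=y^\circ$, with $\partial_v\mathcal P^\circ\approx-l^2$. Consequently
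$$M^\circ(-\mu)\approx l\mu,\qquad M^\circ(\mu+p)\approx-l(\mu+p),\qquad\mathcal P^\circ(\mu+p)\approx-l^2p(p+2\mu).$$
Up to terms of positive weight, the right-hand side of (13) is therefore a constant unit times
$$\frac{\mu(p+\mu)}{p(p+2\mu)}-\frac{\mu(p-\mu)}{p(p-2\mu)}=\frac{-2y^\circ}{p^2-4y^\circ}\approx-\frac12\sum_{j\ge1}\Big(\frac{4c_1b^l}{p^2}\Big)^j,$$
where the unit $c_1$ is the leading coefficient of $y^\circ$. The coefficient of $b^{l+i}$ in (13) thus has valuation at least $-2(l+i)/l$, with equality if $l$ divides $i$. Since $l+i<p-l$, this proves (d). ∎

### 6.3 A zero estimate

**Lemma 10.** *Let $L$ be large, $0<|k|\le L$, and $k\cdot\omega(a)=\sum_mf_mb^m$. Then $|f_m|\ge\exp(-L^{0.991})$ for some $m\le2L^{0.49}$.*

*Proof.* Let $S$ be the support of $k$, so that $|S|\le\sqrt{2L}$. By Lemmas 8 and 9(b), the denominator of $f_m$ divides
$$((2m)!)^{Cm}\prod_{n\in S,\ n>m}\ \prod_{0<|l|\le m}|n-l|^{\lfloor2m/|l|\rfloor}.$$
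For $m\le2L^{0.49}$, the logarithm of this number is $\lesssim L^{0.99}\log^2L$. So it suffices to find such an $m$ with $f_m\ne0$.

*A criterion.* Let $X\in S$ and $\ell\ge1$, and let $p>9\ell$ be a prime factor of $X+\ell$. Suppose that $p$ divides none of the integers
$$k_n,\quad n\pm n'\qquad(n,n'\in S,\ n\ne n',\ n,n'\ge p-\ell).\tag{14}$$
Then $f_m\ne0$ for some $m\le2\ell$.

To see this, choose $n\in S$ and $l\ne0,n$ with $p\mid n-l$ and $|l|$ minimal. Then $|l|\le\ell$ and $n\ge p-\ell$, and the pair $(n,l)$ is unique by (14). By Lemmas 8 and 9(c), the only contribution to $f_{2|l|}$ that is not $p$-integral comes from $-6lk_ny_l^2/(n-l)^2$. By Lemma 9(a), its valuation is at most $-2$. So $f_{2|l|}\ne0$.

We now distinguish four cases. We use Ingham's theorem [16] that $(X,X+Y]$ contains $\gtrsim Y/\log X$ primes if $X^{0.64}\le Y\le X$ and $X$ is large. Put
$$\ell_*=\lfloor L^{0.49}\rfloor,\qquad R=\lceil L^{0.24}\rceil,\qquad S_1=\{n\in S:n\ge9\ell_*\}.$$
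If (14) involves at most $R$ elements of $S$, it excludes only $O(L^{0.48})$ primes larger than $\ell_*$.

(a) *$|S_1|>R$.* Let $X$ be the $R$th largest element of $S$, so that $9\ell_*\le X\le L^{0.76}$. There are $\gtrsim\ell_*/\log L$ primes $p=X+\ell$ with $\ell\le\ell_*$. For them, (14) involves only the $R$ elements $n\ge X$. One of these primes satisfies the criterion.

(b) *$|S_1|\le R$ and $X=\max S\ge L^{0.6}$.* We use the argument of Chebyshev and Erdős. In the product $\prod_{\ell\le\ell_*}(X+\ell)\ge L^{0.6\ell_*}$, the primes up to $10\ell_*$ contribute at most
$$\ell_*!\,(2L)^{\pi(10\ell_*)}\le L^{0.49\ell_*}e^{C\ell_*}.$$
Every larger prime contributes at most $2L$. So the product has $\gtrsim\ell_*$ prime factors $p>10\ell_*$. For them, (14) involves only elements of $S_1$, and the criterion applies again.

(c) *$\log^2L\le X=\max S\le L^{0.6}$.* The interval $(X,X+X^{2/3}]$ contains more than $\log L/\log X$ primes. One of them does not divide $k_X$, which is the only number in (14).

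(d) *$X=\max S<\log^2L$.* Put $E=X^2$, and let $g_l(b)$ be the derivative of the series $\sum k_n\omega_n$ with respect to $y_l=y_{-l}$, evaluated at $y(b)$. Let $e_l$ be its order of vanishing. By Lemma 8, $g_X(0)=6Xk_X$, so $e_X=0$. Also $e_l\ge l$ for $l>X$.

For $j=0,1,\dots$ consider the indices $l$ that minimize $e_l+jl$. For $j=0$ they are at most $X$. The minimizers for $j+1$ do not exceed the smallest minimizer for $j$. So for some $j<X$ there is a unique minimizer $l\le X$. Put $i=e_l+jl$, so that $i\le jX\le E$.

By Lemmas 8 and 9(a),(b) and Cauchy's estimates, the leading coefficient of $g_l$ is a rational number with numerator at most $L\exp(CE^2\log(2E))$. We can thus choose a prime $p$ not dividing this numerator, with $10E<p\lesssim E^3+\log L$.

The terms of (12) with $n\le X$ and of order at most $p+E$ in $b$ have no factor $p$ in their denominators. Split each $y_{l'}$ into its part of order less than $p$, which is $p$-integral, and a remainder $\rho_{l'}=O(b^p)$. Modulo $b^{p+E+1}$ and $p$-integral series,
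$$k\cdot\omega\equiv\sum_{l'\le E}g_{l'}\,\rho_{l'}.$$
The coefficients of $g_{l'}$ up to order $E$ are $p$-integral. By Lemma 9(d), the coefficient of $b^e$ in $g_{l'}$ contributes to $f_{p+i}$ a term of valuation at least $-2-2(i-e)/l'$. This exceeds $-2-2j$ unless $(l',e)=(l,e_l)$, in which case the valuation is exactly $-2-2j$. Hence $f_{p+i}\ne0$, and $p+i\lesssim\log^{12}L$. ∎

### 6.4 From functions to values

A direct union bound over the $e^{C\sqrt L}$ vectors $k$ is too weak, because Lemma 10 allows $k\cdot\omega$ to have about $L^{0.991}$ zeros. We show that, near most points, few of these zeros can cluster. The tool is Pólya's factorization by Wronskians [20].

**Lemma 11.** *Let $L$ be large. Let $f_1,\dots,f_n$, $n\le L$, be linearly independent polynomials of degree $O(L^2)$, and let $W_i$ be the Wronskian of the first $i$ of them. If no $W_i$ vanishes within distance $\varrho$ of $a$, then every non-zero linear combination has $O(n)$ zeros within distance $\varrho L^{-8}$ of $a$.*

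*Proof.* Put $W_0=1$, $r_0=W_1$ and $r_i=W_{i+1}W_{i-1}/W_i^2$, and normalize the $r_i$ so that $r_i(a)=1$. The span has the basis
$$\phi_j=r_0\int_ar_1\int_a\cdots\int_ar_j,\qquad0\le j<n.$$
The $W_i$ have degree $O(L^3)$. For $|w|\le\varrho L^{-7}$ we therefore have $r_i(a+w)=1+O(L^{-3})$, and hence $\phi_j(a+w)=(1+O(L^{-2}))\,w^j/j!$.

By Cauchy's estimate, the maximum of $|\sum c_j\phi_j|$ on a circle $|w|=\rho$ in this disc lies between $\frac12$ and $2n$ times $\max_j|c_j|\rho^j/j!$. The maxima on the circles of radii $\varrho L^{-7}$ and $\varrho L^{-7}/8$ thus differ by a factor of at most $4n8^n$. Jensen's formula concludes the proof. ∎

*Proof of Theorem 2.* Fix an interval $I=[-a_0,a_0]$ and a large integer $L$. By (K1) and Bernstein's approximation theorem, there are polynomials $\tilde\omega_n$, $n\le L$, of degree $O(L^2)$ with $|\tilde\omega_n-\omega_n|\le e^{-L^2}$ on a fixed complex neighbourhood of $I$.

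For $0<|k|\le L$ put $f=k\cdot\tilde\omega$. Then $|f|\lesssim L^3$ on this neighbourhood. By Lemma 10, its maximum on a fixed disc around $0$ is at least $\exp(-2L^{0.991})$. Let $n(u)$ be the number of zeros of $f$ within distance $e^{-u}$ of a point $a\in I$. Jensen's formula, Blaschke factorization and Harnack's inequality give, with a constant $u_0>0$,
$$n(u_0)\lesssim L^{0.991},\qquad\log\frac1{|f(a)|}\lesssim L^{0.991}+\int_{u_0}^\infty n(u)\,du.\tag{15}$$

We approximate the support $S$ of $k$ from outside by sets which are described with increasing precision. Let $Y=L^{0.995}$ and $S_\infty=S\cap(Y,L]$. Let $n_j$ be the number of elements of $S\cap[1,Y]$ in the block $[2^j,2^{j+1})$. We call $(S_\infty,(n_j))$ the *type* of $k$. Since $|S_\infty|\le L^{0.005}$, there are at most $\exp(CL^{0.005}\log L)$ types.

Let $0\le i\le i_*$, where $i_*$ is minimal with $2^{i_*}>Y$. For each $j\ge i$ with $n_j>0$, cut the $j$th block into at most $4^{j-i}n_j$ intervals, each with at most $1+2^{2i-j}/n_j$ integers. This is done in a way that depends only on $i,j,n_j$. Let $T_i$ be the union of $[1,2^i)$, of $S_\infty$, and of those intervals that meet $S\cap[1,Y]$. Then
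$$S\subset T_i,\qquad|T_i|\le3\cdot2^i+|S|.$$
For a given type, the number of possible sets $T_i$ is at most
$$\prod_{j\ge i}(e\,4^{j-i})^{n_j}\le e^{H_i},\qquad H_i=\sum_{j\ge i}n_j\big(1+2(j-i)\big).$$
The numbers $H_i$ decrease to $H_{i_*}=0$, and
$$\sum_{i\ge1}2^iH_{i-1}\lesssim\sum_j2^jn_j\le\Sigma_L(k).\tag{16}$$

Put $H=L^{0.005}\log^2L$. For every type, every $i$ and every possible $T_i$, fix a basis of the span of the $\tilde\omega_n$, $n\in T_i$. Remove from $I$ the points within distance $e^{-H_i-H}$ of the $O(L^4)$ zeros of its Wronskians. For every $k$, remove also the points within distance $e^{-C_1\sqrt L}$ of the zeros of $k\cdot\tilde\omega$, where $C_1$ is a large constant. The removed set has measure at most $L^{-2}$ for large $L$.

At a remaining point $a$, Lemma 11 gives
$$n(u)\lesssim2^i+|S|\quad\text{for }u\ge H_i+2H,\qquad n(u)=0\quad\text{for }u>C_1\sqrt L .$$
Inserting this into (15) and using (16), we obtain
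$$\log\frac1{|f(a)|}\lesssim L^{0.991}H+\Sigma_L(k)+|S|\sqrt L .$$
Finally, $\Sigma_L(k)\le L$ and $|S|\le\sqrt{2\Sigma_L(k)}+L^{0.005}$. Since $|f-k\cdot\omega|\le Le^{-L^2}$, this gives (3) at the level $L$, for all $k$ and all $a\in I$ outside a set of measure $L^{-2}$. The Borel–Cantelli lemma completes the proof. ∎
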